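\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theointro}{Theorem}
\newtheorem*{corointro}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Ct{\widetilde{\mathbb{C}}}
\def\K{\mathbf{K}}
\def\LL{\mathbf{L}}
\def\HH{\mathcal{H}}
\def\X{\mathcal{X}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gm{\mathbb{G}_m}
\def\Ga{\mathbb{G}_a}
\def\vt{\vartheta}
\def\eps{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
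\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\sloppy

\title[Algebro-differential relations and Mahler equations]{The algebro-differential relations between solutions of Mahler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic relations between the entries of a solution of an arbitrary linear Mahler system and all their derivatives. These relations are governed by those of order at most $\kappa$, where $p^{\kappa}$ is the largest power of the radix that is a quotient of two local exponents at $0$. This bound is sharp. Combined with a bound on degrees, it gives algorithms deciding whether Mahler functions with algebraic coefficients are hyperalgebraically independent, and whether they are algebraically independent. We also give a formula for the parametrized difference Galois group of any Mahler system, and show that this group and the ordinary one are computable. The main step is to prove that the K\"ahler differentials of Mahler functions form a torsion-free module over the ring of differential operators.
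\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix an integer $p\geq 2$. A Mahler function is an entry of a vector $f\in\C((z))^n$ satisfying
\begin{equation}\label{syst intro}
f(z^p)=A(z)f(z)
\end{equation}
for some $A\in\GL_n(\C(z))$. The generating series of $p$-automatic sequences are the best known examples. A family of series is \emph{hyperalgebraically independent} if its members and all their derivatives are algebraically independent over $\C(z)$. We consider the problem, studied by Dreyfus, Hardouin and Roques in \cite{DHR18}, of recognizing the families of Mahler functions that have this property.

Their main criterion has two hypotheses: the difference Galois group of \eqref{syst intro} contains $\SL_n(\C)$, and $\det A$ is a monomial. It concludes that the entries of a nonzero solution are hyperalgebraically independent, and that the parametrized Galois group of Hardouin and Singer \cite{HS08} lies between $\SL_n(\Ct)$ and $\C^\times\SL_n(\Ct)$, where $\Ct$ is a differential closure of $\C$. Using \cite{SS19}, Arreche and Singer \cite{AS17} dispensed with the determinant condition and controlled the semisimple part of a reductive Galois group. Adamczewski, Dreyfus and Hardouin \cite{ADH21} then proved that a \emph{single} Mahler function is either rational or hypertranscendental. An algorithmic criterion for equations of order two is given in \cite{CDDM24}. These results do not describe the relations between several functions when the Galois group is arbitrary.

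In that generality, algebraic independence does not imply hyperalgebraic independence, because the derivative of a Mahler function is again a Mahler function. We show that the gap between the two is controlled by the \emph{exponents} of the system at $0$. These are $n$ nonzero complex numbers (see Section \ref{sec hahn}), equal to the eigenvalues of $A(0)$ when this matrix is defined and invertible. Set
$$
\kappa=\max\{k\geq 0 \mid p^k \text{ is a quotient of two exponents}\}.
$$
Let $t_k$ be the transcendence degree over $\C(z)$ of the entries of $f,f',\dots,f^{(k)}$, with $t_{-1}=0$, and let $d$ be the differential transcendence degree of the entries of $f$. The next statement gathers Theorems \ref{theo order}, \ref{theo degree} and \ref{theo reductive}.

\begin{theointro}
Let $f=(f_1,\dots,f_n)^t\in\C((z))^n$ be a solution of any system \eqref{syst intro}.
\begin{enumerate}
\item We have $t_k-t_{k-1}=d$ for all $k\geq\kappa$, and the relations of order at most $\kappa$ determine all the others. In particular, the $f_i$ are hyperalgebraically independent if and only if their derivatives of order at most $\kappa$ are algebraically independent.
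\item If the $f_i$ are hyperalgebraically dependent, they satisfy a nontrivial relation of order at most $\kappa+1$ and degree at most $n(\kappa+1)$.
\item If the system is completely reducible, then \textup{(1)} holds with $0$ in place of $\kappa$.
\end{enumerate}
\end{theointro}

The bound in (1) is attained for every value of $\kappa$ (Section \ref{sec sharp}). Here and below, complete reducibility and irreducibility are understood over $\K=\bigcup_j\C(z^{1/j})$.

\begin{corointro}
Assume that the system is irreducible, or that $\kappa=0$. Then every algebraically independent subfamily of $f_1,\dots,f_n$ is hyperalgebraically independent.
\end{corointro}

The bounds lead to a decision procedure for arbitrary families (Theorem \ref{theo algo}).

\begin{theointro}
There is an algorithm which, given Mahler functions $u_1,\dots,u_m\in\Qb[[z]]$, computes their differential transcendence degree, their transcendence degree, and generators of the ideal of their algebraic relations over $\Qb(z)$.
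\end{theointro}

Linear relations, and hence relations of a prescribed degree, were known to be computable \cite{AF17}. The ideal of all relations had been determined only in special cases; see the discussion in \cite{AF26a}. The Galois theoretic counterpart of these results is the following (Theorem \ref{theo galois} and Corollary \ref{coro algo galois}).

\begin{theointro}
The parametrized difference Galois group of any Mahler system has the form $H^\delta\,\Gamma_1(\C)$, where $\Gamma_1$ is a commutative algebraic group and $H^\delta$ is defined by explicit differential equations whose order is bounded in terms of the exponents. If $A\in\GL_n(\Qb(z))$, this group and the ordinary difference Galois group can be computed.
\end{theointro}

To our knowledge, algorithms for the Galois group of a Mahler system were available only in small rank \cite{Ro18,DP22}. For the shift operator, the ordinary group is computed in every rank by Feng \cite{Fe18}, with a different method. We make no claim about complexity.

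The proofs proceed by linearization. Theorem \ref{theo torsion} says that the differentials of Mahler functions generate a torsion-free module over the differential operators. The exponents put a grading on this module, which bounds the order. Differentiating the algebraic relations turns them into determinantal ones, which bounds the degree. Torsion-freeness then recovers the whole module from finitely many relations, and all transcendence degrees can be read from it.

Several ingredients are borrowed. We use B\'ezivin's theorem \cite{Be94} and the local theory of Roques, Faverjon and Poulet \cite{Ro21,FR25,FP25}. Derivatives are treated as solutions of prolonged systems, as in \cite{Ha08}. K\"ahler differentials were brought to differential algebra by Johnson \cite{Jo69}. Torsion-freeness corresponds to controllability in the sense of Fliess \cite{Fl90}, and is close to the strong connectedness of \cite{CS11}. We do not use the main theorems of \cite{DHR18,AS17,ADH21}; the Mahler case of the last one is contained in Corollary \ref{coro field}.

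Section \ref{sec galois} attaches a connected group to a Mahler system. Section \ref{sec kahler} proves torsion-freeness, and Section \ref{sec relations} derives the bounds. Section \ref{sec param} describes the Galois groups, and Section \ref{sec algo} gives the algorithms. Section \ref{sec appli} contains criteria and examples.

\medskip
\noindent{\bf General conventions.} We write $\HH$ for the field of Hahn series $\sum_{\gamma\in\Q}a_\gamma z^\gamma$ with complex coefficients and well-ordered support, and $\val$ for its valuation. It contains $\K$ and carries the automorphism $\phi:z\mapsto z^p$ and the derivation $\vt=z\frac{d}{dz}$, with
$$\vt\phi=p\,\phi\vt .$$
A \emph{Mahler series} is an entry of a solution in $\HH^n$ of a system
\begin{equation}\label{syst}
\phi(Y)=AY,\qquad A\in\GL_n(\K).
\end{equation}
From now on relations are taken over $\K$ and written with $\vt$. For Laurent series this changes nothing, since $\K$ is algebraic over $\C(z)$ and linearly disjoint from $\C((z))$ over it.

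\section{Mahler systems and algebraic groups}\label{sec galois}

\subsection{Hahn series and exponents}\label{sec hahn}

We start from the following result of Faverjon and Roques \cite{FR25}, made effective by Faverjon and Poulet \cite[Theorem 2 and \S3.2]{FP25}.

\begin{theo}\label{theo FP}
There are an invertible matrix $\Pi$ of Puiseux series and an upper triangular matrix $\Theta$, with entries in $\bigcup_j\C[z^{-1/j}]$ and constant nonzero diagonal entries, such that $\phi(\Pi)\Theta=A\Pi$. If $A\in\GL_n(\Qb(z))$, they can be taken with algebraic coefficients, and one can compute $\Theta$, a ramification index of $\Pi$, and $\Pi$ to any order.
\end{theo}

It implies a theorem of Roques \cite{Ro21}. We recall the argument, which is needed again in Section \ref{sec algo}.

\begin{propo}\label{propo P}
There are $P\in\GL_n(\HH)$ and $\Lambda\in\GL_n(\C)$ such that $\phi(P)=AP\Lambda^{-1}$.
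\end{propo}

\begin{proof}
Let $c_1,\dots,c_n$ be the diagonal entries of $\Theta$. We take $P=\Pi\,\Xi$ and solve $\phi(\Xi)\Lambda=\Theta\,\Xi$, with $\Xi$ unipotent upper triangular and $\Lambda$ upper triangular with diagonal $(c_i)$. By induction on $j-i$, the $(i,j)$ entry of this equation reads $c_j\phi(\Xi_{ij})-c_i\Xi_{ij}=h-\Lambda_{ij}$, where $h$ is already known and is supported in $\Q_{\leq 0}$. Let $\Lambda_{ij}$ be the constant term of $h$. Then
\begin{equation}\label{eq Xi}
\Xi_{ij}=\sum_{k\geq 1}c_i^{k-1}c_j^{-k}\,\phi^{-k}(h-\Lambda_{ij})
\end{equation}
is a solution. It is a Hahn series because only finitely many terms contribute below any negative exponent.
\end{proof}

An automorphism of a $\C$-vector space is \emph{locally finite} if every vector lies in a stable subspace of finite dimension.

\begin{lem}\label{lem const}
Let $W$ be a $\C$-vector space with a locally finite automorphism $\phi$, and let $F$ be a $\phi$-stable subfield of $\HH$ containing $\C$. Every $\phi$-stable $F$-subspace $N$ of $F\otimes_\C W$ equals $F\otimes_\C(N\cap W)$.
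\end{lem}

\begin{proof}
We may assume that $\dim W<\infty$, that $F=\HH$ and, passing to an exterior power, that $N$ is a line. Choose a generator $x$ of valuation $0$, with constant term $e\in W$, and write $\phi(x)=\lambda x$. Then $\val\lambda=0$ and $\phi(e)\in\C e$. The image $\bar x$ of $x$ in $\HH\otimes(W/\C e)$ has positive valuation and satisfies $\phi(\bar x)=\lambda\bar x$. Thus $p\val\bar x=\val\bar x$, which forces $\bar x=0$.
\end{proof}

Let $V$ be an $\HH$-vector space with a $\phi$-semilinear bijection, and let $W\subset V$ be a stable $\C$-subspace on which it is locally finite. Applying the lemma to the kernel shows that
\begin{equation}\label{eq inj}
\HH\otimes_\C W\longrightarrow V \text{ is injective.}
\end{equation}
For $V=\HH$, this says that a finite-dimensional $\phi$-stable $\C$-subspace of $\HH$ lies in $\C$. Hence every solution of \eqref{syst} in $\HH^n$ has the form $Pv$ with $v\in\C^n$. For the same reason, $P$ is unique up to a constant right factor and $\Lambda$ is unique up to conjugation.

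The \emph{exponents} of \eqref{syst} are the eigenvalues of $\Lambda$. If $A(0)$ is defined and invertible, one can take $\Lambda=A(0)$ and $P=\lim_k A^{-1}\phi(A^{-1})\cdots\phi^{k-1}(A^{-1})\Lambda^k$.

\begin{lem}\label{lem bezivin}
A finite-dimensional $\K$-subspace of $\HH$ that is stable by $\phi$ and $\vt$ is contained in $\K$.
\end{lem}

\begin{proof}
An element $y$ of this space satisfies a linear differential equation over some $\C(z^{1/j})$. The nonzero parts of $y$ supported in the classes of $\Q$ modulo $\frac1j\Z$ are linearly independent solutions. So they are finite in number, and $y$ is a Puiseux series. By B\'ezivin's theorem \cite{Be94}, in the form \cite[Theorem 1.2]{ADH21}, a Puiseux series satisfying both a linear Mahler equation and a linear differential equation over $\K$ lies in $\K$.
\end{proof}

\subsection{The group of a Mahler system}

Let $B=\K[P,\det P^{-1}]\subset\HH$, and let $\X\subset\GL_{n,\K}$ be the closed subvariety with coordinate ring $B$. The next result is a variant of the torsor theorem of \cite{vdPS97}.

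\begin{propo}\label{propo torsor}
The field $\K$ is algebraically closed in $\Frac B$. There are a connected algebraic subgroup $H$ of $\GL_n(\C)$, normalized by $\Lambda$, and $T\in\GL_n(\K)$ such that $\X=TH_\K$. Thus evaluation at $Q=T^{-1}P$ identifies $\K\otimes_\C\C[H]$ with $B$. The ring $B$ is $\phi$-simple.
\end{propo}

\begin{proof}
The algebraic closure of $\K$ in $\Frac B$ is finite over $\K$ and stable by $\phi$ and $\vt$. It equals $\K$ by Lemma \ref{lem bezivin}. So $\X$ is geometrically integral.

Let $\phi$ act on $\HH[X,\det X^{-1}]$ by $\phi(X)=AX\Lambda^{-1}$. The ideal of $\X_\HH$ is $\phi$-stable. In the coordinates $Y=P^{-1}X$ we have $\phi(Y)=\Lambda Y\Lambda^{-1}$, so $\phi$ is locally finite on $\C[Y,\det Y^{-1}]$. By Lemma \ref{lem const}, $\X_\HH=PH_\HH$ for an integral closed subvariety $H$ of $\GL_n(\C)$ that contains the identity and is stable under conjugation by $\Lambda$.

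If $h\in H$, then $Ph\in\X(\HH)$. Since $P$ is a generic point of $\X$ over $\K$, this gives $\X h\subset\X$, hence $Hh\subset H$. A closed submonoid of $\GL_n$ is a subgroup, so $H$ is a group and $\X$ is an $H$-torsor. The field $\K$ is $C_1$ by Tsen's theorem. By Steinberg's theorem \cite[III.2.3]{Se97}, torsors under connected linear groups over such a field have a rational point. We let $T$ be one.

Finally, Lemma \ref{lem const} shows that the zero set in $\X_\HH$ of a proper $\phi$-ideal of $B$ is $PH'_\HH$, with $H'\subset H$ nonempty and defined over $\C$. It therefore contains a point $Ph$ with $h\in H$. This point is generic over $\K$, so the ideal is zero.
\end{proof}

\subsection{Prolongations}\label{sec prol}

For $k\geq0$, consider the ring morphism
$$\tau_k:\HH\to\HH[\eps]/(\eps^{k+1}),\qquad \tau_k(y)=\sum_{j\leq k}\vt^j(y)\frac{\eps^j}{j!}.$$
We regard $n\times n$ matrices over the target as matrices of size $n(k+1)$ over $\HH$. Let $D$ be the operator $x(\eps)\mapsto x(\eps/p)$. The relation $\vt\phi=p\phi\vt$ shows that $P_k=\tau_k(P)$ satisfies
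$$\phi(P_k)=\big(D\tau_k(A)\big)\,P_k\,(D\Lambda)^{-1}.$$
So Proposition \ref{propo torsor} applies to $P_k$. We denote the resulting objects by $B_k$, $\X_k$, $H_k$, $T_k$ and $Q_k$. Here $B_k=B[\vt P,\dots,\vt^kP]$, and $H_k\subset\GL_n(\C[\eps]/(\eps^{k+1}))$ is stable under $h(\eps)\mapsto\Lambda h(\eps/p)\Lambda^{-1}$. The ring $B_\infty=\bigcup_kB_k$ is $\phi$-simple and geometrically integral over $\K$.

\section{The differentials of Mahler series}\label{sec kahler}

Let $\Omega$ be the space of K\"ahler differentials of the field extension $\HH/\K$. Elements of $\HH$ are algebraically independent over $\K$ if and only if their differentials are linearly independent over $\HH$. The operators $\phi$ and $\vt$ extend to $\Omega$ by
$$\phi(a\,db)=\phi(a)\,d\phi(b),\qquad \vt(a\,db)=\vt(a)\,db+a\,d\vt(b),$$
and we still have $\vt\phi=p\phi\vt$. Thus $\Omega$ is a left module over the ring $\HH[\vt]$ of differential operators.

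\begin{theo}\label{theo torsion}
The $\HH[\vt]$-submodule of $\Omega$ generated by the differentials of all Mahler series is torsion-free.
\end{theo}

\subsection{Invariant forms}

Let $W_k$ be the $\C$-span of the entries of the matrices $\vt^j(P^{-1}dP)$ with $j\leq k$. Let $M_k$ be the $\K$-span of the entries of the matrices $\vt^j(dP\,P^{-1})$ with $j\leq k$. Both spaces are $\phi$-stable, because
$$\phi(P^{-1}dP)=\Lambda(P^{-1}dP)\Lambda^{-1},\qquad \phi(dP\,P^{-1})=A(dP\,P^{-1})A^{-1}.$$
Since $d$ commutes with $\vt$, we have
$$\tau_k(P^{-1}dP)=Q_k^{-1}dQ_k,\qquad \tau_k(dP\,P^{-1})=T_k(dQ_k\,Q_k^{-1})T_k^{-1}.$$
Identify $B_k$ with $\K\otimes\C[H_k]$. Then $W_k$ is the space of left invariant $1$-forms on $H_k$, and $M_k$ is the $\K$-span of the right invariant ones. In particular,
$$\Omega_{B_k/\K}=B_k\otimes_\C W_k=B_k\otimes_\K M_k .$$
Put $W=\bigcup_kW_k$ and $M=\bigcup_kM_k$. The $\HH$-span of $dB_\infty$ in $\Omega$ is
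$$\Omega_\infty=\HH\otimes_\C W=\HH\otimes_\K M .$$

\begin{lem}\label{lem biinv}
If $w\in W\cap M$ satisfies $\vt w=0$ and $\phi w=cw$ with $c\in\C$, then $w=0$.
\end{lem}

\begin{proof}
Choose $k$ with $w\in W_k\cap M_k$. Replacing the system by its $k$th prolongation, we drop the index $k$ from $H$, $T$ and $Q$. The form $w$ is left and right invariant. It is therefore given by an $\mathrm{Ad}(H)$-invariant linear form on $\Lie H$, and comes from $H/[H,H]\simeq\Gm^r\times\Ga^s$. Let $\chi_1,\dots,\chi_r$ be a basis of the characters of $H$. There are a unique morphism $\psi:H\to\Ga$ and unique $\lambda_i\in\C$ such that
$$w=dy+\sum_i\lambda_i\frac{du_i}{u_i},\qquad y=\psi(Q),\quad u_i=\chi_i(Q).$$
The equation $\vt w=0$ says that
$$g=\vt y+\sum_i\lambda_i\frac{\vt u_i}{u_i}$$
has zero differential. So $g$ is algebraic over $\K$. As it lies in $B_\infty$, we get $g\in\K$.

Suppose first that all the $\lambda_i$ vanish. Then $\vt y\in\K$, and likewise $\phi y-cy\in\K$. Lemma \ref{lem bezivin}, applied to $\K+\K y$, gives $y\in\K$. Hence $w=0$.

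Suppose now that some $\lambda_i$ is nonzero. The identity component of the normalizer of $H$ acts trivially on the characters of $H$. After replacing $\phi$ by one of its powers, and $p,A,\Lambda,c$ accordingly, we may thus assume that conjugation by $\Lambda$ fixes each $\chi_i$. We have $\phi(Q)=a\,\Lambda Q\Lambda^{-1}$ with $a=\phi(T)^{-1}AT\Lambda^{-1}$. This matrix lies in $H(\K)$, because $\phi(Q)$ and $\Lambda Q\Lambda^{-1}$ lie in $H(\HH)$. Therefore
$$\phi(u_i)=r_iu_i,\qquad \phi(y)=b+\psi(\Lambda Q\Lambda^{-1}),$$
with $r_i=\chi_i(a)\in\K^\times$ and $b=\psi(a)\in\K$. By the uniqueness of $\psi$ and of the $\lambda_i$, the equation $\phi w=cw$ forces $c=1$ and $\phi(y)=y+b$. It follows that
\begin{equation}\label{eq res}
p\,\phi(g)-g=\vt b+\sum_i\lambda_i\frac{\vt r_i}{r_i}.
\end{equation}

Choose $x=z^{1/j}$ such that $g$, $b$ and the $r_i$ lie in $\C(x)$. For $\zeta\in\C^\times$, let $\rho(\zeta)$ be the residue at $x=\zeta$ of the rational form $g\,dz/z$. The pull-back of this form by $x\mapsto x^p$ is $p\phi(g)\,dz/z$, and this map is unramified on $\C^\times$. Taking residues in \eqref{eq res} gives
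$$\rho(\zeta^p)-\rho(\zeta)=\sum_i\lambda_i\,\nu_\zeta(r_i)\qquad(\zeta\in\C^\times),$$
where $\nu_\zeta$ is the order of vanishing at $\zeta$.

The function $\rho$ has finite support. So there is a $\Q$-linear map $\pi:\C\to\Q$ such that the $m_i=\pi(\lambda_i)$ and the $\pi(\rho(\zeta))$ are integers, with the $m_i$ not all zero. Set $q=\prod_\zeta(x-\zeta)^{\pi(\rho(\zeta))}$. Then $\prod_ir_i^{m_i}$ and $\phi(q)/q$ have the same divisor on $\C^\times$. Hence $u=q^{-1}\prod_iu_i^{m_i}$ satisfies $\phi(u)=\gamma x^eu$ with $\gamma\in\C^\times$ and $e\in\Z$. The series $ux^{-e/(p-1)}$ is then an eigenvector of $\phi$, so it is constant. Thus $\prod_i\chi_i(Q)^{m_i}\in\K$. This is impossible, since $Q$ is a generic point of $H$ and $\prod_i\chi_i^{m_i}$ is a nontrivial character.
\end{proof}

\subsection{Proof of Theorem \ref{theo torsion}}

Finitely many Mahler series are entries of one solution $Pv$ of one system. So it is enough to show that $\Omega_\infty$ is torsion-free.

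The module $M$ is finitely generated over $\K[\vt]$, which is a left and right principal ideal domain. Hence its torsion submodule $M'$ has finite dimension over $\K$, and $M/M'$ is free. The torsion submodule of $\Omega_\infty$ is therefore $\HH\otimes_\K M'$. It is $\phi$-stable. By Lemma \ref{lem const}, it also equals $\HH\otimes_\C W'$, where $W'$ is its intersection with $W$. Both $M'$ and $W'$ are stable by $\phi$ and $\vt$.

Suppose that they are nonzero. Let $\mathbf m$ be a $\K$-basis of $M'$ and $\mathbf w$ a $\C$-basis of $W'$, written as columns, and write $\mathbf w=R\,\mathbf m$. We have
$$\phi\mathbf m=A_1\mathbf m,\quad \vt\mathbf m=A_2\mathbf m,\quad \phi\mathbf w=C_1\mathbf w,\quad \vt\mathbf w=C_2\mathbf w,$$
with $A_i$ over $\K$, $C_i$ over $\C$, and $A_1$ invertible. Hence $\phi(R)=C_1RA_1^{-1}$ and $\vt R=C_2R-RA_2$. By Lemma \ref{lem bezivin}, the entries of $R$ lie in $\K$. So $W'\subset W\cap M$.

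On $W'$, the endomorphism $\vt$ is conjugate to $p\vt$, hence nilpotent. Its kernel is nonzero and $\phi$-stable, so it contains an eigenvector of $\phi$. This contradicts Lemma \ref{lem biinv}.\qed

\begin{coro}\label{coro field}
Every element of the field generated by the Mahler series either lies in $\K$ or is hypertranscendental over $\K$.
\end{coro}

\begin{proof}
Such an element $y$ lies in $\Frac B$ for some system. If $y$ is hyperalgebraic, then $dy$ is torsion, so $dy=0$. Thus $y$ is algebraic over $\K$, and Proposition \ref{propo torsor} gives $y\in\K$.
\end{proof}

\section{Algebro-differential relations}\label{sec relations}

Let $f=Pv\in\HH^n$ be a solution of \eqref{syst}. Let $t_k$ be the transcendence degree of $F_k=\K(f,\vt f,\dots,\vt^kf)$ over $\K$, with $F_{-1}=\K$. The sequence $t_k-t_{k-1}$ is nonincreasing, and its limit $d$ is the differential transcendence degree of $f$. We define $\ord(f)$ as the least $k\geq0$ such that $t_k-t_{k-1}=d$.

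Let $I\subset\K\{y_1,\dots,y_n\}$ be the ideal of differential polynomials vanishing at $f$. Let $I_k$ be the set of its elements of order at most $k$, and $[I_k]$ the differential ideal they generate. The following standard lemma explains in what sense $I_k$ determines $I$.

\begin{lem}\label{lem ideal}
If $k\geq\ord(f)$, there is $s\notin I$ of order at most $k$ such that
$$I=\{R\mid s^mR\in[I_k]\text{ for some }m\geq0\}.$$
If $\ord(f)=0$, then $I$ is the radical of $[I_0]$, and every algebraically independent family in $\K(f)$ is hyperalgebraically independent.
\end{lem}

\begin{proof}
Renumber so that $\vt^kf_1,\dots,\vt^kf_d$ is a transcendence basis of $F_k/F_{k-1}$. For $i>d$, let $R_i\in I_k$ be the minimal polynomial of $\vt^kf_i$ over $F_{k-1}(\vt^kf_1,\dots,\vt^kf_d)$, with denominators cleared. Put $s=\prod_{i>d}\partial R_i/\partial(\vt^ky_i)$, so that $s\notin I$.

Using the derivatives of the $R_i$, any $R$ multiplied by a power of $s$ is congruent modulo $[I_k]$ to a polynomial in the $\vt^jy_i$ with $i\leq d$ and $j>k$, whose coefficients have order at most $k$. Since $t_m-t_k=(m-k)d$ for all $m\geq k$, the corresponding $\vt^jf_i$ are algebraically independent over $F_k$. If $R\in I$, the coefficients therefore lie in $I_k$. The reverse inclusion holds because $I$ is prime.

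Let $\ord(f)=0$. The radical of $[I_0]$ is prime by Kolchin's irreducibility theorem \cite[Chapter IV, Proposition 10]{Ko73}. It does not contain $s$, so it equals $I$. Finally, if $\omega_1,\dots,\omega_d$ is any basis of $\sum_i\HH\,df_i$, the forms $\vt^j\omega_i$ with $j\leq m$ span a space of dimension $t_m=(m+1)d$. So they are linearly independent, which gives the last assertion.
\end{proof}

\subsection{The order of the relations}

\begin{theo}\label{theo order}
We have $\ord(f)\leq\kappa$.
\end{theo}

\begin{proof}
The vector $\omega=P^{-1}df$ satisfies $\phi(\omega)=\Lambda\omega$. So its entries span a $\phi$-stable $\C$-space $V$, on which the eigenvalues of $\phi$ are exponents. Put $V_k=V+\vt V+\dots+\vt^kV$ and $V_{-1}=0$. By the Leibniz rule, $V_k$ has the same $\HH$-span as the $d(\vt^jf_i)$ with $j\leq k$. By \eqref{eq inj}, $t_k=\dim_\C V_k$. We must therefore prove that the surjection
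$$\vt:V_k/V_{k-1}\longrightarrow V_{k+1}/V_k$$
is injective for $k\geq\kappa$.

Let $[c]$ denote the generalized eigenspace of $\phi$ for the eigenvalue $c$. The map $\vt$ sends $V_k[c]$ into $V_{k+1}[c/p]$, so it is enough to consider $x\in V_k[c]$ with $\vt x\in V_k$. Suppose that $x\notin V_{k-1}$. Since $V_k[c]=V_{k-1}[c]+\vt^k(V[cp^k])$, the number $cp^k$ is an exponent. As $k+1>\kappa$, the number $c/p$ is not an exponent. Hence
$$\vt x\in V_k[c/p]=V[c/p]+\vt(V_{k-1}[c])=\vt(V_{k-1}[c]).$$
But $\vt$ is injective on $V_k$ by Theorem \ref{theo torsion}. So $x\in V_{k-1}$, a contradiction.
\end{proof}

The entries of $P$ themselves form a solution of the Mahler system $\phi(X)=AX\Lambda^{-1}$, whose exponents are the quotients of those of \eqref{syst}. Consequently
\begin{equation}\label{eq kappa'}
\ord(P)\leq\kappa':=\max\{k\geq0\mid p^k=c_1c_2/(c_3c_4)\text{ for some exponents }c_i\}.
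\end{equation}

\subsection{The degree of the relations}

\begin{theo}\label{theo degree}
If $d<n$, there are homogeneous $R_1,\dots,R_{n-d}\in I_{\kappa+1}$, of degree at most $n(\kappa+1)$, such that the matrix $\big(\partial R_a/\partial(\vt^{\kappa+1}y_i)\big)(f)$ has rank $n-d$.
\end{theo}

\begin{proof}
Put $N=n(\kappa+1)$ and $r=t_\kappa$. Since $d<n$, we have $r<N$. Consider the vector $x=\tau_\kappa(f)=T_\kappa Q_\kappa v\in\HH^N$. Let $(\xi_i)$ be the image of a basis of $\Lie H_\kappa$ under conjugation by $T_\kappa$, and let $C=\vt(T_\kappa)T_\kappa^{-1}$. All these matrices have entries in $\K$.

We have $dx=\sum_i(\xi_ix)\,\eta_i$, where the $\eta_i$ form a basis of the right invariant forms on $H_\kappa$. So a row $l\in\HH^N$ satisfies $l\,dx=0$ if and only if $l\,\xi_ix=0$ for all $i$. In particular, the vectors $\xi_ix$ span a space of dimension $r$, say with basis $\xi_1x,\dots,\xi_rx$. Since $H_\kappa$ is defined over $\C$, we have $\vt(Q_\kappa)Q_\kappa^{-1}\in\HH\otimes\Lie H_\kappa$. Hence $\vt x-Cx$ lies in the same space.

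Let $X=\tau_\kappa(y)$ be the corresponding vector of differential indeterminates. The minors of size $r+1$ of the matrix
$$(\xi_1X,\ \dots,\ \xi_rX,\ \vt X-CX)$$
vanish at $f$. They are homogeneous of degree $r+1\leq N$, and have order at most $\kappa+1$. Each has the form $l(X)(\vt X-CX)$, and the rows $l(x)$ obtained in this way span $\{l\mid l\,dx=0\}$.

The partial derivatives at $f$ of such a minor with respect to the $\vt^{\kappa+1}y_i$ are, up to the factor $\kappa!$, the last $n$ entries of $l(x)$. The space $\{l\mid l\,dx=0\}$ has dimension $N-t_\kappa$. Its subspace on which the last $n$ entries vanish has dimension $N-n-t_{\kappa-1}$. The difference is $n-d$ by Theorem \ref{theo order}, so we can select $n-d$ minors as required.
\end{proof}

\subsection{Completely reducible systems}

The system \eqref{syst} is \emph{irreducible} if no nonzero proper subspace $U\subset\K^n$ satisfies $AU=\phi(U)$. It is \emph{completely reducible} if it is equivalent over $\K$ to a direct sum of irreducible systems.

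\begin{theo}\label{theo reductive}
If $H$ is reductive, then $\ord(P)=0$, and $\ord(f)=0$ for every solution $f\in\HH^n$. The group $H$ is reductive when the system is completely reducible.
\end{theo}

\begin{proof}
We begin with the last assertion. The fixed space $V\subset\C^n$ of the unipotent radical of $H$ is nonzero and stable by $H$ and $\Lambda$. The $\HH$-spans of $PV$ and $TV$ coincide, so $U=T(\K\otimes V)$ satisfies $AU=\phi(U)$. If the system is irreducible, then $V=\C^n$ and $H$ is reductive. For a direct sum we take $P$ block diagonal. Then $H$ embeds in the product of the groups of the blocks and surjects onto each of them, so its unipotent radical is trivial.

Assume now that $H$ is reductive. Let $S\neq0$ be a finite-dimensional $\K$-space with a $\phi$-semilinear bijection. Let $a$ be the coefficient of the term of lowest valuation in the determinant of a matrix of $\phi$. It does not depend on the basis, even if we allow bases of $\HH\otimes S$. Call $-\log_p|a|/\dim S$ the \emph{weight} of $S$. Say that $S$ is \emph{pure of weight $j$} if all its simple subquotients have weight $j$. A $\K$-linear bijection $\theta$ with $\theta\phi=p\phi\theta$ raises weights by $1$.

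We claim that $M_0$ is pure of weight $0$. It suffices to show that every nonzero $\phi$-stable subspace $S\subset M_0$ has weight $0$. By Lemma \ref{lem const}, $\HH\otimes S=\HH\otimes S'$, where $S'=W_0\cap(B\otimes S)$. Right translations by $H$ preserve $B\otimes S$ and $W_0$. So $S'$ is a submodule of the coadjoint representation $W_0=(\Lie H)^*$, and $\phi$ acts on it through conjugation by $\Lambda$. Some power of $\Lambda$ lies in the identity component of the normalizer of $H$. As $H$ is reductive, this power acts by an inner automorphism. The determinant of $H$ on $S'$ is trivial on the centre and on $[H,H]$, hence trivial. So the determinant of $\phi$ on $S'$ is a root of unity, which proves the claim.

Put $M_{-1}=0$ and $d_j=\dim M_j/M_{j-1}$. The map $\vt$ induces $\K$-linear surjections $M_j/M_{j-1}\to M_{j+1}/M_j$. Hence $M_j/M_{j-1}$ is pure of weight $j$, and $d_0\geq d_1\geq\cdots$. To obtain the opposite inequalities, fix $k$ and use the derived flag of control theory:
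$$U_{-1}=M_{k+1},\qquad U_0=M_k,\qquad U_{i+1}=\{m\in U_i\mid\vt m\in U_i\}\quad(i\geq0).$$
These are $\phi$-stable $\K$-subspaces, and $\vt$ induces $\K$-linear injections $U_i/U_{i+1}\to U_{i-1}/U_i$ for $i\geq0$. So $U_i/U_{i+1}$ is pure of weight $k-i$ and has dimension at most $d_{k+1}$. The chain stabilizes at a finite-dimensional $\vt$-stable space, which is zero by Theorem \ref{theo torsion}.

Now count the Jordan--H\"older factors of weight $0$ of $M_k$ in the two filtrations. We find $d_0=\dim U_k/U_{k+1}\leq d_{k+1}$. Thus $d_j$ is constant, that is, $\ord(P)=0$. By Lemma \ref{lem ideal}, a transcendence basis of $\K(f)\subset\K(P)$ is hyperalgebraically independent. Hence $d=t_0$ and $\ord(f)=0$.
\end{proof}

\section{The parametrized difference Galois group}\label{sec param}

We work in the framework of \cite{DHR18}. Let $\ell=\log z$, with $\phi(\ell)=p\ell$, and let $\delta=\ell\vt$. This derivation commutes with $\phi$, and $\delta\ell=\ell$. Let $\Ct$ be a differential closure of $\C$ and $\LL=\Frac(\Ct\otimes_\C\K(\ell))$. We write $G$ for the difference Galois group of \eqref{syst} over $\K$, and $G^\delta$ for its parametrized Galois group over $\LL$. See \cite{vdPS97,HS08} for the definitions and basic properties.

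Let $\Gamma\subset\GL_n\times\Gm$ be the Zariski closure of the group generated by $(\Lambda,p)$. Let $\Gamma_0$ be its image in $\GL_n$, and let $\Gamma_1=\{e\mid(e,1)\in\Gamma\}$. Since $\Gamma$ surjects onto $\Gm$, there is a matrix $N$ with $(N,1)\in\Lie\Gamma$. For a matrix $g$ over $\Ct$, put $\nabla g=\delta g+[N,g]$.

\begin{theo}\label{theo galois}
For suitable fundamental matrices, $G=H\,\Gamma_0(\C)$ and $G^\delta=H^\delta\,\Gamma_1(\C)$, where
$$H^\delta=\Big\{g\in\GL_n(\Ct)\ \Big|\ \sum_{j=0}^k\frac{\nabla(\nabla-1)\cdots(\nabla-j+1)\,g}{j!}\,\eps^j\in H_k(\Ct)\Big\}$$
and $k$ is any integer with $k\geq\ord(P)$. One can always take $k=\kappa'$. If $H$ is reductive, then $G^\delta=H(\Ct)\,\Gamma_1(\C)$.
\end{theo}

\begin{lem}\label{lem simple}
Let $R$ be a $\phi$-simple $\C$-algebra on which $\phi$ is locally finite, and let $B'$ be one of $\K$, $B$, $B_\infty$. Then $B'\otimes_\C R$ is $\phi$-simple.
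\end{lem}

\begin{proof}
Let $J$ be a nonzero $\phi$-ideal. By Lemma \ref{lem const}, $(\Frac B')\,J$ contains a nonzero finite-dimensional $\phi$-stable subspace $V$ of $R$. The set $\{b\in B'\mid bV\subset J\}$ is a nonzero $\phi$-ideal of $B'$, so it contains $1$. Hence $J\cap R\neq0$, and $1\in J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo galois}]
Denote the tautological point of $\Gamma$ by $(E,\ell)$. On $\C[\Gamma]$, let $\phi$ be the translation by $(\Lambda,p)$ and $\delta$ the invariant derivation attached to $(N,1)$. Thus $\phi E=\Lambda E$ and $\delta E=NE=EN$. Put
$$S_0=\LL\otimes_{\C[\ell^{\pm1}]}\C[\Gamma],\qquad S=B_\infty\otimes_\K S_0,$$
with $\delta=\ell\vt$ on $B_\infty$.

The ring $\Ct\otimes\C[\Gamma]$ is $\phi$-simple, because $(\Lambda,p)$ generates a dense subgroup of $\Gamma$. The rings $S_0$ and $S$ are localizations of its tensor products with $\K$ and $B_\infty$, so they are $\phi$-simple by Lemma \ref{lem simple}. Hence $S$ is a parametrized Picard--Vessiot ring over $\LL$ for the direct sum of the systems with matrices $A$ and $\Lambda$. Fundamental matrices are $U=PE$ and $E$. By the Galois correspondence, $G^\delta$ consists of the matrices $g$ such that $\sigma(U)=Ug$ for some $(\phi,\delta)$-automorphism $\sigma$ of $S/\LL$.

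For such a $\sigma$, write $\sigma(E)=Ee$. Since $\sigma$ fixes $\ell$, we have $e\in\Gamma_1(\Ct)$. The equation $\delta(Ee)=NEe$ gives $\delta e=0$, so $e\in\Gamma_1(\C)$. Conversely, each $e\in\Gamma_1(\C)$ comes from an automorphism that is trivial on $B_\infty$, and then $g=e$. It remains to show that the automorphisms fixing $E$ give the group $H^\delta$.

Let $g\in\GL_n(\Ct)$ and $\gamma=EgE^{-1}$. Extend $\vt$ to $S$ as $\ell^{-1}\delta$. We ask whether $P\mapsto P\gamma$ defines a differential automorphism of $S/S_0$; such an automorphism commutes with $\phi$, since $\phi(\gamma)=\Lambda\gamma\Lambda^{-1}$. Let $I$ be the ideal of relations of $P$. Because $\X_m$ is an $H_m$-torsor, $P\gamma$ satisfies $I_m$ if and only if $\tau_m(\gamma)\in H_m(S_0)$. So the automorphism exists if and only if this holds for every $m$.

Assume that it holds for $m=k$. Then $P\gamma$ satisfies $[I_k]$, and $P_k\mapsto P_k\tau_k(\gamma)$ is an automorphism of $B_k\otimes S_0$. The Picard--Vessiot ring $S_0$ is a finite product of domains $S_{0,i}$, so $S$ is the product of the domains $B_\infty\otimes S_{0,i}$. If $s$ is the polynomial of Lemma \ref{lem ideal}, then $s(P\gamma)$ is nonzero in each factor. Hence $P\gamma$ satisfies $I$. The single condition $\tau_k(\gamma)\in H_k(S_0)$ is therefore necessary and sufficient.

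We have $\vt^j=\ell^{-j}\delta(\delta-1)\cdots(\delta-j+1)$ and $\delta(EgE^{-1})=E(\nabla g)E^{-1}$. If $h(\eps)$ is the sum appearing in the statement, this gives
$$\tau_k(\gamma)=E\,h(\eps/\ell)\,E^{-1}.$$
By Section \ref{sec prol} and density, $H_k$ is stable under the action of $\Gamma$ given by this formula. So the condition is equivalent to $h\in H_k(\Ct)$. The values of $k$ announced in the statement come from \eqref{eq kappa'} and Theorem \ref{theo reductive}.

Finally, $B\otimes_\C\C[\Gamma_0]$ is $\phi$-simple by Lemma \ref{lem simple}. It is a Picard--Vessiot ring over $\K$ for the same direct sum. Its automorphisms are the products of the maps $E\mapsto Ee$ with $e\in\Gamma_0(\C)$ and of the maps $P\mapsto PEgE^{-1}$ with $g\in H$. Hence $G=H\,\Gamma_0(\C)$.
\end{proof}

\section{Algorithms}\label{sec algo}

\subsection{Effective Hahn series}

For $m\geq1$, let $\Sigma_m$ be the set of $\gamma\in\Z[1/p]$ such that $\gamma\geq-m$ and the base $p$ digits of the fractional part of $-\gamma$ have sum at most $m$. A Hahn series with algebraic coefficients is \emph{effective} if we are given $m$ such that its support lies in $\Sigma_m$, and an algorithm computing each coefficient. A Mahler function in $\Qb[[z]]$, specified by an equation and enough initial terms, is effective. Other ways of computing with Hahn series are developed in \cite{FR24,FP25}.

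\begin{lem}\label{lem effective}
Sums, products, and images by $\phi$ and $\vt$ of effective series are effective. If $A\in\GL_n(\Qb(z))$, then after replacing $z$ by a suitable power of $z$, one can compute $\Lambda$ and a matrix $P$ with effective entries.
\end{lem}

\begin{proof}
In the first assertion only products need an argument. Digit sums are subadditive, so $\Sigma_m+\Sigma_m\subset\Sigma_{2m}$. Let $\gamma=\gamma_1+\gamma_2$ with $\gamma_i\in\Sigma_m$ and $p^e\gamma\in\Z$, where $e\geq0$. Suppose that one of the fractional parts of the $-\gamma_i$ has its last nonzero digit in position $e'>e$. Their addition then produces a carry in each of the positions $e+1,\dots,e'$. Each carry lowers the total digit sum, so $e'\leq e+2m$. Thus the $\gamma_i$ lie in the finite set $p^{-e-2m}\Z\cap[-m,\gamma+m]$.

After the change of variable, the entries of $\Pi$ and $\Theta$ in Theorem \ref{theo FP} are effective Laurent series. Consider \eqref{eq Xi}, with $h$ effective and supported in $\Sigma_m\cap\Q_{\leq0}$. For $\gamma$ in this set, the total digit sum of $-\gamma$ is at most $2m$. So $\Xi_{ij}$ is supported in $\Sigma_{2m}$. Its coefficient at $\gamma<0$ involves only the finitely many $k$ with $p^k\gamma\geq-m$.
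\end{proof}

The next lemma is due to Adamczewski and Faverjon for power series \cite{AF17}.

\begin{lem}\label{lem linear}
Let $A\in\GL_n(\Qb(z))$ and let $f$ be a solution of \eqref{syst} with effective entries. The space $\cL$ of rows $l\in\K^n$ with $lf=0$ has a basis in $\Qb(z)^n$, and one can compute such a basis.
\end{lem}

\begin{proof}
Clear the denominators of a relation, and split it along a $\Qb$-basis of $\C$ and along the classes of exponents modulo $\Z[1/p]$. This shows that $\cL$ is defined over $\Qb(z^{1/p^e})$ for some $e$. Since $\cL=\phi(\cL)A$, we can take $e=0$.

Let $h(\cL)$ be the degree of a Pl\"ucker vector of $\cL$ with coprime polynomial entries. Let $a$ bound the degrees of the entries of a nonzero polynomial multiple of $A^{-1}$. Then
$$p\,h(\cL)=h(\phi\cL)=h(\cL A^{-1})\leq h(\cL)+na .$$
By Cramer's rule, $\cL$ is spanned by polynomial rows of degree at most $na/(p-1)$.

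We can test whether $y=lf$ vanishes for a given polynomial row $l$. Indeed, linear algebra yields a nontrivial equation $\sum_ia_i\phi^i(y)=0$. If $y\neq0$, two terms have the same valuation, so $\val y$ is one of the numbers $(\val a_i-\val a_j)/(p^j-p^i)$. It suffices to compute the coefficients of $y$ at these exponents.

Now start from the $\Qb$-space of polynomial rows $l$ of degree at most $na/(p-1)$. Enumerate $\Q$, and impose one after the other the vanishing of the coefficients of $lf$. Stop when all vectors of a basis of the current space pass the test. This happens eventually, because the dimension is finite.
\end{proof}

Monomials in the entries of $f$ and their derivatives are entries of effective solutions of tensor products of prolonged systems. So the lemma computes the relations of any prescribed order and degree. In particular, the field $F=\Qb(z)(f,\vt f,\vt^2f,\dots)$ has a zero test, and we can compute in it.

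\subsection{Computing the relations and the groups}

\begin{theo}\label{theo algo}
Let $A$ and $f$ be as in Lemma \ref{lem linear}, and let $u_1,\dots,u_m$ be given polynomials over $\Qb(z)$ in the entries of $f$ and their derivatives. One can compute the transcendence degree of $u_1,\dots,u_m$ over $\K$, their differential transcendence degree, and generators of the ideal of their algebraic relations over $\Qb(z)$. These also generate the ideal of relations over $\K$.
\end{theo}

The second theorem of the introduction follows by taking for $A$ a direct sum of companion matrices.

\begin{proof}
Compute $\Lambda$, and hence $\kappa$. Then compute a basis of the relations of $f$ of order at most $\kappa+1$ and degree at most $n(\kappa+1)$. The \emph{linearization} of a relation $R$ is the row of $F[\vt]^n$ whose $i$th entry is
$$\sum_j\frac{\partial R}{\partial(\vt^jy_i)}(f)\,\vt^j .$$
Let $\cN'$ be the left module generated by the linearizations of our basis. It is contained in the kernel $\cN$ of the map $F[\vt]^n\to\Omega$ that sends the standard basis to the $df_i$.

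Some $d$ of the $f_i$ are hyperalgebraically independent, so $\cN$ has rank at most $n-d$. By Theorem \ref{theo degree}, $\cN'$ contains $n-d$ rows whose coefficients of $\vt^{\kappa+1}$ are linearly independent. Hence $\cN'$ and $\cN$ both have rank $n-d$.

The ring $F[\vt]$ is Euclidean. Column operations give $V\in\GL_n(F[\vt])$ such that the matrix of generators of $\cN'$, multiplied on the right by $V$, is in column echelon form. It has $n-d$ nonzero columns followed by $d$ zero columns, and this determines $d$. Let $\pi:F[\vt]^n\to F[\vt]^d$ send a row $e$ to the last $d$ entries of $eV$.

The map $\pi$ is surjective and kills $\cN'$. It also kills $\cN$, because $\cN/\cN'$ is torsion. The module $\ker\pi/\cN$ has rank $0$ and embeds in $F[\vt]^n/\cN$, which is torsion-free by Theorem \ref{theo torsion}. So $\ker\pi=\cN$. We have thus computed an isomorphism between $\sum_iF[\vt]\,df_i$ and $F[\vt]^d$. The induced map $\HH[\vt]^d\to\Omega$ is injective, since its image has rank $d$.

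By the chain rule we can now write each $du_i$ as an element of $F[\vt]^d$. The transcendence degree $t$ of the $u_i$ is the rank of these elements over $F$. Their differential transcendence degree is the rank over $F[\vt]$. Both are obtained by elimination.

Finally, for $j=1,2,\dots$, use Lemma \ref{lem linear} to compute the ideal generated over $\Qb(z)$ by the algebraic relations of degree at most $j$ between the $u_i$. Stop when this ideal is prime of dimension $t$, which is decidable by Gr\"obner basis methods. This happens eventually. The ideal found is contained in the ideal of all relations, which is prime of the same dimension, so the two coincide. The last assertion follows from Lemma \ref{lem linear}.
\end{proof}

\begin{coro}\label{coro algo galois}
If $A\in\GL_n(\Qb(z))$, one can compute the groups $H$, $H_{\kappa'}$, $\Gamma$ and a matrix $N$. Theorem \ref{theo galois} then gives $G$ and $G^\delta$.
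\end{coro}

\begin{proof}
Replacing $z$ by a power of $z$ changes neither Galois group. So we may assume that $P$ is effective. Theorem \ref{theo algo} gives the ideal of $\X_k$ for any $k$. The group $H_k$ consists of the $h$ such that $R(Xh)$ lies in this ideal for each generator $R$. Reduction modulo a Gr\"obner basis turns this condition into equations over $\Qb$ for $h$. The Zariski closure $\Gamma$ of a finitely generated matrix group over $\Qb$ is computable \cite{DJK05}, and $N$ is found by linear algebra.
\end{proof}

\begin{rem}
Algebras of Mahler functions over $\Qb$ attached to pairwise multiplicatively independent radices are linearly disjoint over $\Qb(z)$ \cite{AF26b}, and replacing $p$ by a power does not change the class of Mahler functions. So Theorem \ref{theo algo} also handles families of power series involving several radices.
\end{rem}

\section{Applications}\label{sec appli}

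\subsection{Practical criteria}

The first criterion is immediate from Lemma \ref{lem ideal} and Theorems \ref{theo order} and \ref{theo reductive}.

\begin{coro}
Assume that \eqref{syst} is completely reducible, or that $A(0)$ is defined and invertible and no quotient of two of its eigenvalues is a positive power of $p$. Let $f\in\HH^n$ be a solution. Then the ideal of algebro-differential relations of $f$ is the radical of the differential ideal generated by its algebraic relations. Every algebraically independent family in $\K(f)$ is hyperalgebraically independent.
\end{coro}

The next one recovers the main theorem of \cite{DHR18}, without the condition on the determinant (compare \cite{AS17}).

\begin{coro}\label{coro SL}
Let $n\geq2$ and assume that $G\supset\SL_n(\C)$. The entries of any nonzero solution in $\HH^n$ are hyperalgebraically independent. If $\det A=c\,\phi(a)/a$ with $c\in\C^\times$ and $a\in\K^\times$, then $G^\delta=\SL_n(\Ct)\,\Gamma_1(\C)$. Otherwise $G^\delta=\GL_n(\Ct)$.
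\end{coro}

\begin{proof}
By Theorem \ref{theo galois}, $G/H$ is commutative. So the connected group $H$ is $\SL_n$ or $\GL_n$. It is $\SL_n$ exactly when $\det P\in\K$. Since eigenvectors of $\phi$ in $\HH$ are constant, this is equivalent to the stated condition on $\det A$. The group $H$ is transitive on nonzero vectors, so the entries of $TQv$ are algebraically independent for $v\neq0$. We conclude with Theorems \ref{theo reductive} and \ref{theo galois}.
\end{proof}

For the Rudin--Shapiro system, $p=2$, $G=\GL_2(\C)$ \cite{Ro18} and $\det A=-1/(2z)$. Then $\det\Lambda=-1/2$, so $\det\Gamma_1=\{\pm1\}$ and
$$G^\delta=\{g\in\GL_2(\Ct)\mid\det g=\pm1\}.$$
This agrees with the general criterion of \cite{DHR18}, and corrects the value $\GL_2(\Ct)$ stated for this example in the arXiv version of that paper.

\subsection{Sharpness}\label{sec sharp}

Let $g=\prod_{i\geq0}(1-2z^{p^i})$ and $u=\sum_{i\geq0}z^{p^i}$. For $k\geq1$, the vector $f=(g,\ gu,\ g\,\vt^ku)^t$ solves the system with matrix
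$$A=\frac1{1-2z}\begin{pmatrix}1&0&0\\-z&1&0\\-p^{-k}z&0&p^{-k}\end{pmatrix},$$
for which $\kappa=k$.

Consider first the upper left block of size $2$. It has $\Lambda=\mathrm{Id}$ and $P=g\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$, so its group $H$ is a connected subgroup of $\Gm\times\Ga$. Neither $g$ nor $u$ lies in $\K$. Hence $H$ projects onto both factors and is the whole group. By Theorem \ref{theo order} applied to this block, $g$ and $u$ are hyperalgebraically independent.

The derivatives of $f$ of order less than $k$ generate the same field as the $\vt^jg$ with $j<k$ and the $\vt^ju$ with $j<2k$. So they are algebraically independent, while $d=2$. Thus $\ord(f)=\kappa$, and the first nontrivial relation has order exactly $\kappa$. In particular, no bound on the order can depend only on $n$, $p$ and the degrees of the entries of $A$.

The extra derivative in Theorem \ref{theo degree} is also needed. The vector $(g,g^m)^t$ solves a system with $n=2$ and $\kappa=0$, and its algebraic relations all have degree at least $m$.

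\end{document}
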